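\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\1}{\mathds{1}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\alp}{\boldsymbol{\alpha}}
\newcommand{\sig}{\boldsymbol{\sigma}}
\newcommand{\pscal}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\| #1\|}
\newcommand{\tr}{{\rm Tr}\,}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Beyond the Scott correction in Dirac-Fock theory]{The Dirac, Schwinger and relativistic corrections in Dirac-Fock theory}
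\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the term of order $Z^{5/3}$ which follows the Scott correction in the Dirac-Fock energy of a large neutral atom, with or without exchange and for every coupling $\alpha Z<1$. For positive ions we determine the difference between the Dirac-Fock and Hartree-Fock energies to the same accuracy.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The ground state of a heavy atom cannot be computed exactly, but its energy has a remarkably simple expansion in the nuclear charge $Z$. For the non-relativistic neutral atom this reads, in atomic units,
\begin{equation}
E_{\rm NR}(Z)=e_{\rm TF}\,Z^{\frac73}+\frac{Z^2}{2}-\frac{11}{9}\,c_{\rm X}\,Z^{\frac53}+o(Z^{\frac53}).
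\label{eq:NR}
\end{equation}
The Thomas-Fermi term is due to Lieb and Simon~\cite{LS77}, and the Scott term to Hughes~\cite{Hug90} and Siedentop and Weikard~\cite{SW87}. The third term was established by Fefferman and Seco~\cite{FS94}; see Ivrii~\cite{Ivr12} for another proof, with any number of spin states. It is the sum of Dirac's exchange energy $-c_{\rm X}Z^{5/3}$ and of Schwinger's correction~\cite{Sch81}, which is $2/9$ times as large. By the works of Bach~\cite{Bac92} and of Graf and Solovej~\cite{GS94}, the Hartree-Fock energy also satisfies~\eqref{eq:NR}.

Relativity modifies this expansion when $Z\to\infty$ with $\kappa=\alpha Z$ fixed, where $\alpha$ is the fine structure constant. Schwinger~\cite{Sch80} predicted a shift of the Scott term. His argument was refined by Dmitrieva and Plindov~\cite{DP82} and by Englert~\cite{Eng88,Eng26}. To first order in $\kappa^2$, the formal calculation gives a further term, approximately equal to $2.075\,\kappa^2Z^{5/3}$.

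For the pseudo-relativistic kinetic energy, the Scott correction was proved in~\cite{FSW08,SSS10}, and Ivrii~\cite{Ivr18} obtained the next order for $\kappa<2/\pi$ by microlocal methods. For models built on the Dirac operator, all the results known to us stop at the Scott term. The Brown-Ravenhall model was treated in~\cite{FSW09} and the Furry picture by Handrek and Siedentop~\cite{HS15}. Dirac-Fock theory~\cite{ES99,ES01,Ser22} is different in that the electronic subspace depends on the state. In this theory Fournais, Lewin and Triay~\cite{FLT} derived the Scott correction for neutral atoms, without exchange, when $\kappa$ is below a critical charge $\nu_0\in[0.9,1]$. Meng and Siedentop~\cite{MS24} reached all $\kappa<1$ for a rotation-invariant variant of this model, and deduced the Scott correction for Mittleman's max-min energy. The recent proof of the Esteban-Lewin-S\'er\'e conjecture by Ammari and Qiu~\cite{AQ26} gives $\nu_0=1$, so that the theorem of~\cite{FLT} now covers all $\kappa<1$ as well.

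In this paper we obtain the next term in Dirac-Fock theory. We allow any $\kappa<1$, and we can include the exchange energy, which contributes at this order. The relativistic part of the $Z^{5/3}$ term turns out to be exactly quadratic in $\kappa$, with the predicted coefficient. We also treat ions, for which the Scott correction was conjectured in~\cite{FLT}.

Like~\cite{FSW08,HS15}, we study the difference between the relativistic and the non-relativistic energies. Our first ingredient is a formula for the relativistic shift of a sum of eigenvalues. We prove it by differentiating with respect to the speed of light. Once the deep levels have been compared with those of hydrogen, the leading Weyl law is the only semi-classical input. The second ingredient is a bound on the negative energy component of a state. It develops an idea of~\cite{FLT}, where the cost of changing projections is estimated by the Coulomb energy. Our version requires neither a spectral gap nor any smallness for the mean field of the state, and this is why $\nu_0$ plays no role here.

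Section~\ref{sec:main} contains the statements. The linear result is proved in Section~\ref{sec:linear}, the bound on negative energies in Section~\ref{sec:negative}, and the main theorem in Section~\ref{sec:proof}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Eigenvalue sums of screened Dirac-Coulomb operators}

Let $p=-i\nabla$ and let $D_0=\alp\cdot p+\beta$ be the free Dirac operator on $L^2(\R^3,\C^4)$, in the standard representation. For $0<\kappa<1$ we denote by $D_\kappa$ the distinguished self-adjoint realization of $D_0-\kappa/|x|$. Its form domain is $H^{1/2}$ and
\begin{equation}
c_\kappa|D_0|\leq|D_\kappa|\leq3|D_0|
\label{eq:MM}
\end{equation}
for some $c_\kappa>0$, by~\cite{MM17} and Hardy's inequality. Thus $D_t:H^{1/2}\to H^{-1/2}$ is an isomorphism for $0\leq t<1$. Since it depends continuously on $t$, its inverse is bounded uniformly in $t\in[0,\kappa]$. We will often use Kato's inequality $|x|^{-1}\leq\frac\pi2|p|$.

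After a dilation, $t^{-2}(D_t-1)$ becomes
$$\boxed{H_t:=\frac{\alp\cdot p}{t}+\frac{\beta-1}{t^2}-\frac1{|x|},\qquad 0<t\leq\kappa.}$$
The speed of light is now $1/t$. We complete this family by $H_0:=p^2/2-1/|x|$ on $L^2(\R^3,\C^2)$. For a bounded self-adjoint operator $W$ we set
$$P^+_W:=\1(H_t+W\geq-t^{-2}),\qquad P_W^-:=1-P^+_W,$$
with $P^+_W=1$ if $t=0$. Assume that $W$ is relatively compact and that $0\leq W\leq\omega_0:=\sqrt{1-\kappa^2}/4$. We call $\lambda_1(t,W)\leq\lambda_2(t,W)\leq\cdots$ the negative eigenvalues of $H_t+W$ in the range of $P_W^+$, followed by zeros if there are finitely many. Given an integer $N$, we define
$$\boxed{S_t(W):=\sum_{j=1}^N\lambda_j(t,W).}$$
The relativistic part of the Scott coefficient of~\cite{HS15,FLT} is the convergent series
$$s(\kappa):=\sum_{j\geq1}\big(\lambda_j(\kappa,0)-\lambda_j(0,0)\big).$$

Let $\cW(\omega)$ be the set of radial functions $W$, locally Lipschitz in $r=|x|>0$ and vanishing at infinity, such that
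$$0\leq W\leq\omega,\qquad |(rW)'|\leq\omega.$$
If $W=\rho*|x|^{-1}$ with $\rho\geq0$ radial and integrable, then Newton's theorem gives $(rW)'=\int_{|y|>r}\rho(y)|y|^{-1}dy$. Hence $W\in\cW(\norm{W}_\infty)$.

For $0<q\leq1$, let $e_{\rm TF}(q)$ be the minimum of the Thomas-Fermi functional
$$\frac3{10}(3\pi^2)^{\frac23}\int\rho^{\frac53}-\int\frac{\rho(y)}{|y|}\,dy+\frac12\cD(\rho),\qquad \cD(\rho):=\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy,$$
over $\rho\geq0$ with $\int\rho=q$. By~\cite{LS77} there is a unique minimizer $\rho_q$. Its potential $w_q:=\rho_q*|y|^{-1}$ is bounded and, for some $\mu_q\geq0$,
$$\rho_q=\frac{(2V_q)^{3/2}}{3\pi^2},\qquad V_q:=\Big(\frac1{|y|}-w_q-\mu_q\Big)_+.$$
We introduce the two finite positive constants
\begin{equation}
\boxed{c_{\rm X}(q):=\frac1{\pi^3}\int_{\R^3} V_q^2,\qquad c_{\rm rel}(q):=\frac{\sqrt2}{7\pi^2}\int_{\R^3}\Big(|y|^{-\frac72}-V_q(y)^{\frac72}\Big)dy.}
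\label{eq:constants}
\end{equation}
The constants in~\eqref{eq:NR} are $e_{\rm TF}(1)$ and $c_{\rm X}(1)$.

\begin{theorem}[Relativistic shift of eigenvalue sums]\label{thm:linear}
Let $0<\kappa<1$ and $\Lambda,q>0$. Let $h\to0$ with $h^3N\to q$, and let $W_h\in\cW(\Lambda h^2)$. Then
\begin{equation}
S_\kappa(W_h)-S_0(W_h)=s(\kappa)+O(h).
\label{eq:linear1}
\end{equation}
If in addition $q\leq1$ and
\begin{equation}
h^{-2}W_h(y/h^2)\to w_q(y)\quad\text{locally uniformly on }\R^3\setminus\{0\},
\label{eq:TFlimit}
\end{equation}
then
\begin{equation}
S_\kappa(W_h)-S_0(W_h)=s(\kappa)+\kappa^2c_{\rm rel}(q)\,h+o(h).
\label{eq:linear2}
\end{equation}
\end{theorem}

No rate is required in~\eqref{eq:TFlimit}. This will allow us to apply the theorem to self-consistent potentials.

\subsection{Dirac-Fock theory with and without exchange}

By a \emph{state} we mean an operator $0\leq\gamma\leq1$ on $L^2(\R^3,\C^4)$ with $\tr\gamma\leq N$ and $\tr|p|\gamma<\infty$. Its density is denoted by $\rho_\gamma$. The exchange operator $K_\gamma$ has the kernel $\gamma(x,y)/|x-y|$, and
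$$X(\gamma):=\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy.$$
We write $X(\gamma,\gamma')=\tr K_\gamma\gamma'$ for the associated scalar product. Recall that
\begin{equation}
0\leq K_\gamma\leq\rho_\gamma*|x|^{-1}\leq\frac\pi2\tr|p|\gamma,\qquad X(\gamma)\leq\cD(\rho_\gamma).
\label{eq:K}
\end{equation}
Let $b\in\{0,1\}$. The mean-field operator of $\gamma$ is
$$D_{\kappa,\gamma}:=D_\kappa+\alpha\big(\rho_\gamma*|x|^{-1}-bK_\gamma\big),$$
and the state is called \emph{admissible} if $\gamma\leq\1(D_{\kappa,\gamma}\geq0)$. Following~\cite{ES01,Ser22,FLT}, the Dirac-Fock energy is
$$\boxed{E^{\rm DF}_b(\kappa,\alpha,N):=\inf_{\gamma\ \rm admissible}\Big\{\tr(D_\kappa-1)\gamma+\frac\alpha2\big(\cD(\rho_\gamma)-bX(\gamma)\big)\Big\}.}$$
The reduced model of~\cite{FLT} corresponds to $b=0$ and the full model to $b=1$. No symmetry is imposed on $\gamma$. The non-relativistic counterpart is, in atomic units,
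$$E^{\rm HF}_b(Z,N):=\inf_{\substack{0\leq\gamma\leq1\\ \tr\gamma\leq N}}\Big\{\tr\Big(\frac{p^2}2-\frac Z{|x|}\Big)\gamma+\frac12\big(\cD(\rho_\gamma)-bX(\gamma)\big)\Big\},$$
where $\gamma$ acts on $L^2(\R^3,\C^2)$ and has finite kinetic energy.

\subsection{The third term}

\begin{theorem}[Third order expansion in Dirac-Fock theory]\label{thm:main}
Let $0<\kappa<1$ and $b\in\{0,1\}$. Let $Z\to\infty$ with $\alpha=\kappa/Z$ and $N/Z\to q\in(0,\infty)$. Then
\begin{equation}
\alpha^{-2}E^{\rm DF}_b(\kappa,\alpha,N)=E^{\rm HF}_b(Z,N)+s(\kappa)Z^2+O(Z^{\frac53}).
\label{eq:main1}
\end{equation}
If $q\leq1$, then
\begin{equation}
\alpha^{-2}E^{\rm DF}_b(\kappa,\alpha,N)=E^{\rm HF}_b(Z,N)+s(\kappa)Z^2+\kappa^2c_{\rm rel}(q)Z^{\frac53}+o(Z^{\frac53}).
\label{eq:main2}
\end{equation}
For neutral atoms we have
\begin{multline}
\alpha^{-2}E^{\rm DF}_b(\kappa,\alpha,Z)=e_{\rm TF}(1)Z^{\frac73}+\Big(\frac12+s(\kappa)\Big)Z^2\\
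+\Big(\kappa^2c_{\rm rel}(1)-\Big(\frac29+b\Big)c_{\rm X}(1)\Big)Z^{\frac53}+o(Z^{\frac53}).
\label{eq:main3}
\end{multline}
\end{theorem}

The main theorem of~\cite{FLT} is the first line of~\eqref{eq:main3} with an error $o(Z^2)$, for $b=0$ and $\kappa<\nu_0$. Together with the non-relativistic Scott formula for ions~\cite{Bac89,Ivr12}, \eqref{eq:main1} gives the extension to ions conjectured there, with the Thomas-Fermi energy evaluated at the actual values of $N$ and $Z$. The expansion~\eqref{eq:NR} is used only to pass from~\eqref{eq:main2} to~\eqref{eq:main3}.

\begin{remark}[Value of the coefficient]
We have $V_1(y)=F(|y|/a)/|y|$, where $a=\frac12(3\pi/4)^{2/3}$ and $F$ solves $F''=x^{-1/2}F^{3/2}$, $F(0)=1$, $F(\infty)=0$. Two integrations by parts give
$$c_{\rm rel}(1)=3\Big(\frac{3\pi}4\Big)^{-\frac43}\Big(F'(0)^2-\int_0^\infty|F'|^3\Big)\simeq2.075.$$
This is the coefficient predicted in~\cite[Sec.~9]{Eng26}. An integral of the form~\eqref{eq:constants} also appears in Ivrii's pseudo-relativistic result~\cite{Ivr18}.
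\end{remark}

\begin{remark}
We obtain no rate in the remainder $o(Z^{5/3})$. Molecules and the critical coupling $\kappa=1$ are not covered.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:linear}}\label{sec:linear}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The constants $c,C>0$ may depend on $\kappa,\Lambda,q$. They do not depend on $t\in[0,\kappa]$ unless we write $C_t$. We always assume that $\omega\leq\omega_0$.

\subsection{Estimates in partial waves}

We write four-spinors as $\psi=(u,t\chi)$. If $W$ is a function, the equation $(H_t+W)\psi=\lambda\psi$ reads
\begin{equation}
\sig\cdot p\,\chi=Uu,\qquad \sig\cdot p\,u=(2+t^2U)\chi,\qquad U:=|x|^{-1}-W+\lambda,
\label{eq:system}
\end{equation}
where $\sig$ are the Pauli matrices. This remains true for $t=0$, with $\chi:=\sig\cdot p\,u/2$.

Recall from~\cite[Sec.~4.6 and 7.4]{Tha92} that $L^2(\R^3,\C^4)$ is an orthogonal sum of \emph{channels} which reduce $H_t$ and all radial potentials. They carry a label $k\in\mathbb Z\setminus\{0\}$, and each label occurs $2|k|$ times. In a channel, $u$ and $\chi$ are represented by functions $f,g\in L^2(\R_+,dr)$, and $H_t(f,tg)=(a_1,a_2/t)$ with
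\begin{equation}
a_1=-g'+\frac krg-\frac fr,\qquad a_2=f'+\frac krf-\Big(2+\frac{t^2}r\Big)g.
\label{eq:radial}
\end{equation}
This operator is essentially self-adjoint on $C_c^\infty(0,\infty)$ when $k^2-t^2>1/4$. Its eigenvalues are simple and of the form
$$t^{-2}\big((1+t^2\nu^{-2})^{-\frac12}-1\big),\qquad \nu=n-|k|+\sqrt{k^2-t^2},$$
with an integer $n\geq|k|$. They lie in $[-\min(1,2n^{-2}),0)$. The rest of the spectrum is $(-\infty,-2t^{-2}]\cup[0,\infty)$.

Let $A=H_t+t^{-2}$. Along an increasing segment of invertible self-adjoint operators the inverse decreases, so that $(A+\norm W)^{-1}\leq(A+W)^{-1}\leq A^{-1}$. The min-max principle for these bounded operators gives
\begin{equation}
\lambda_j(t,0)\leq\lambda_j(t,W)\leq\lambda_j(t,0)+\norm W,\qquad |\lambda_j(t,W)|\leq \min(1,Cj^{-\frac23}).
\label{eq:mono}
\end{equation}
For a radial function $W$ the same argument applies in each channel. Therefore
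\begin{equation}
\parbox{0.8\textwidth}{the eigenvalues $\lambda_j(t,W)\leq-E$ belong to channels with $|k|\leq CE^{-1/2}$, and each channel contains at most $CE^{-1/2}$ of them.}
\label{eq:count}
\end{equation}

\begin{lemma}[Lower component in a channel]\label{lem:elliptic}
Let $0<t\leq\kappa$ and let $\psi=(f,tg)$ belong to the domain of $H_t$ in a channel with label $k$. Set
$$Y:=\norm{a_1}+\norm{a_2}+k^{-2}\norm\psi\leq2\norm{H_t\psi}+k^{-2}\norm\psi.$$
Then $\norm{r^{-1/2}g}\leq CY$. If $|k|\geq2$, then also $\norm{g/r}\leq CY/|k|$.
\end{lemma}

\begin{proof}
If $|k|=1$ and $t\geq1/2$, this follows from Kato's inequality and the uniform bound on $D_t^{-1}$. In all other cases $k^2-\frac14-t^2\geq k^2/2$, and we may take $f,g\in C_c^\infty(0,\infty)$. Hardy's inequality gives $\norm{f'+kf/r}\geq|k+\frac12|\,\norm{f/r}$. Using it for $k$ and $-k$ in~\eqref{eq:radial}, we find
$$|k+\tfrac12|\,\norm{f/r}\leq2\norm g+t^2\norm{g/r}+\norm{a_2},\qquad |k-\tfrac12|\,\norm{g/r}\leq\norm{f/r}+\norm{a_1}.$$
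Hence $\norm{f/r}\leq C|k|^{-1}(\norm g+Y)$ and $\norm{g/r}\leq C(k^{-2}\norm g+|k|^{-1}Y)$. Next we test the second relation in~\eqref{eq:radial} against $g$, integrate by parts and insert the first one. This yields
$$2\norm g^2\leq\big(\norm{f/r}+\norm{a_1}\big)\norm f+\norm g\norm{a_2}\leq C|k|Y\norm g+Ck^2Y^2.$$
So $\norm g\leq C|k|Y$ and $\norm{g/r}\leq CY/|k|$. Finally $\norm{r^{-1/2}g}^2\leq\norm g\norm{g/r}$.
\end{proof}

For $W\in\cW(\omega)$ we choose orthonormal eigenfunctions $\psi_j=(u_j,t\chi_j)$ for the eigenvalues $\lambda_j=\lambda_j(t,W)<0$, each lying in one channel. For small $k$, the next lemma improves on the previous one by using that a weakly bound electron spends little time near the nucleus.

\begin{lemma}[Eigenfunctions near the nucleus]\label{lem:ode}
Let $0<t\leq\kappa$ and $W\in\cW(\omega)$. Then
\begin{equation}
\big|2\norm{\chi_j}^2+\lambda_j\big|\leq\omega,
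\label{eq:virial}
\end{equation}
and this also holds for $t=0$. Let $(\psi_j)_{j\in\cJ}$ be finitely many eigenfunctions in one channel with label $k$, such that $|\lambda_j|+\omega\leq E$. Then
\begin{equation}
\norm{|x|^{-\frac12}\chi_j}\leq C(E+k^{-2})
\label{eq:single}
\end{equation}
and
\begin{equation}
\sum_{j\in\cJ}\norm{|x|^{-\frac12}\chi_j}^2\leq C\Big(\frac E{|k|}+E^2|\cJ|\Big).
\label{eq:channel}
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $j$, take $f,g$ real and set $\tilde U=2+t^2U$. The equations are
$$f'=-\frac krf+\tilde Ug,\qquad g'=\frac krg-Uf.$$
With $e:=Uf^2+\tilde Ug^2-2kfg/r$, they imply
\begin{equation}
(fg)'=\tilde Ug^2-Uf^2,\qquad (re)'=2g^2+(rU)'(f^2+t^2g^2).
\label{eq:identities}
\end{equation}
Since $\int(1+r^{-1})(f^2+g^2)<\infty$, the function $re$ tends to $0$ along a sequence $r\to0$ and along a sequence $r\to\infty$. The same is true of $rfg$. As $(rU)'=\lambda-(rW)'$, integration of the second identity gives~\eqref{eq:virial}.

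We have $\norm{H_t\psi}\leq E$, so~\eqref{eq:single} follows from Lemma~\ref{lem:elliptic}. It implies~\eqref{eq:channel} unless $Ek^2\leq c_0$, where $c_0$ is a small constant at our disposal. We assume the latter and put $r_0=1/(2E)$ and $R=18k^2\leq r_0$. On $(0,r_0]$ we have $\frac12\leq rU\leq\frac32$ and $|(rU)'|\leq E$.

\subsubsection*{$\bullet$ The region $R/2\leq r\leq r_0$}
We use the Sonin-type function
$$J(r):=r^{-\frac12}\big(re-\tfrac12fg\big)=r^{\frac12}\Big(Uf^2+\tilde Ug^2-\frac{2k+1/2}{r}fg\Big).$$
In this region $Uf^2+\tilde Ug^2\geq2r^{-1/2}|fg|$ and $|2k+\frac12|/r\leq\frac56r^{-1/2}$. Thus $J$ is bounded above and below by constant multiples of $r^{-1/2}f^2+r^{1/2}g^2$. From~\eqref{eq:identities},
$$J'=r^{-\frac12}\Big((rU)'(f^2+t^2g^2)-t^2Ug^2+\frac{k+1/4}rfg\Big),$$
whence $|J'|\leq C(E+r^{-2}+|k|r^{-3/2})J$. The integral of the factor over $[R/2,r_0]$ is bounded uniformly. With $J_0:=J(r_0)$, Gronwall's lemma gives
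\begin{equation}
cJ_0\leq r^{-\frac12}f^2+r^{\frac12}g^2\leq CJ_0\qquad\text{on }[R/2,r_0].
\label{eq:amplitude}
\end{equation}
In particular $\int_{R/2}^{r_0}g^2/r\leq CJ_0/|k|$.

\subsubsection*{$\bullet$ The other two regions}
Let $F=\int_0^Rf^2$ and $G=\int_0^Rg^2$. Integrating $(rfg)'$ and $(re)'$ over $(0,R)$ and using~\eqref{eq:amplitude} at $R$, we obtain
$$\tfrac12F\leq\sqrt{FG}+(2R+2)G+CRJ_0,\qquad 2G\leq C|k|J_0+E(F+G).$$
The first inequality gives $F\leq Ck^2(G+J_0)$. For $c_0$ small, the second then gives $G\leq C|k|J_0$, and so $F\leq C|k|^3J_0$. Let $\theta$ be a cutoff equal to $1$ on $[0,R/2]$ and to $0$ beyond $R$, with $|\theta'|\leq Ck^{-2}$. For $\theta\psi$ we have
$$a_1=\theta(\lambda-W)f-\theta'g,\qquad a_2=t^2\theta(\lambda-W)g+\theta'f.$$
Lemma~\ref{lem:elliptic} therefore yields $\int_0^{R/2}g^2/r\leq Ck^{-4}(F+G)\leq CJ_0/|k|$. By~\eqref{eq:virial}, $\int_{r_0}^\infty g^2/r\leq E^2$. Altogether,
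$$\norm{r^{-\frac12}g_j}^2\leq C|k|^{-1}J_{0,j}+E^2.$$

\subsubsection*{$\bullet$ Summing the amplitudes}
It remains to show that $\sum_\cJ J_{0,j}\leq CE$. Let $I=[r_0/2,r_0]$. By~\eqref{eq:identities} and~\eqref{eq:amplitude},
$$\int_I(Uf^2+\tilde Ug^2)\geq cJ_0r_0^{\frac12},\qquad\Big|\int_I(Uf^2-\tilde Ug^2)\Big|\leq CJ_0.$$
For $c_0$ small, $r_0$ is large, and we deduce that
$$\int_If^2\geq cJ_0r_0^{\frac32},\qquad \int_I|f'|^2\leq CJ_0r_0^{\frac12}\leq\frac{C_1}{r_0}\int_If^2.$$
Consider $\gamma_I=\sum_\cJ|\1_If_j\rangle\langle\1_If_j|$ on $L^2(I)$. It satisfies $0\leq\gamma_I\leq1$ and $\tr(-\Delta_I)\gamma_I\leq C_1r_0^{-1}\tr\gamma_I$, where $\Delta_I$ is the Neumann Laplacian. At least half of the trace of $\gamma_I$ is thus carried by the Neumann modes with eigenvalue at most $2C_1/r_0$. There are at most $Cr_0^{1/2}$ such modes. Hence $cr_0^{3/2}\sum_\cJ J_{0,j}\leq\tr\gamma_I\leq Cr_0^{1/2}$, which is the claim.
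\end{proof}

The derivative of $\lambda_j$ with respect to $t^2$ will be $-Q_j$, where
$$Q_j:=\pscal{\chi_j,U_j\chi_j},\qquad U_j=|x|^{-1}-W+\lambda_j.$$
We set $Q_j=0$ if $\lambda_j=0$, and we write $\lambda_j^0$, $Q_j^0$ when $W=0$. Let $0<\eta\leq1$ and let $\cJ$ be any finite set of indices with $|\lambda_j|+\omega\leq E$. By~\eqref{eq:virial}, $|Q_j|\leq\norm{|x|^{-1/2}\chi_j}^2+E^2$. Using~\eqref{eq:channel} for $|k|\leq\eta E^{-1/2}$ and~\eqref{eq:single} for the other channels, we get
\begin{equation}
\sum_{j\in\cJ}|Q_j|\leq C\big(\eta E^{\frac12}+\eta^{-4}E^2|\cJ|\big).
\label{eq:sumQ}
\end{equation}
A dyadic summation based on~\eqref{eq:mono} then gives
\begin{equation}
\sum_{|\lambda_j^0|\leq E}|Q_j^0|\leq CE^{\frac12}.
\label{eq:sumQ0}
\end{equation}

\subsection{The deep levels}

Fix a smooth real function $\varphi$, supported in $[-\frac54,-\frac45]$, such that $\sum_{i\in\mathbb Z}\varphi((4/5)^i\lambda)^2=1$ for $\lambda<0$.

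\begin{lemma}[Comparison with hydrogen]\label{lem:deep}
For $0<t\leq\kappa$, $W\in\cW(\omega)$ and $E\geq\omega$,
$$\Big|\sum_j\varphi(\lambda_j/E)^2Q_j-\sum_j\varphi(\lambda^0_j/E)^2Q^0_j\Big|\leq C\omega^{\frac23}E^{-\frac16}.$$
\end{lemma}

\begin{proof}
We may assume $E\leq5/4$, since otherwise both sums vanish. The support of $\varphi(\cdot/E)$ then avoids the spectrum of $H_t$ and of $H_t+W$ below $-t^{-2}$. At most $CE^{-3/2}$ indices contribute, and for them~\eqref{eq:virial} gives
$$Q_j=\norm{|x|^{-\frac12}\chi_j}^2-\lambda_j^2/2+O(E\omega).$$
Since $|\lambda_j-\lambda_j^0|\leq\omega$, the last two terms contribute $O(\omega E^{-1/2})$ to the difference, which is within the claimed bound.

For the first term we work in one channel, with $k^2\leq C/E$. Define $B(f,tg)=r^{-1/2}g$ and
$$z=\norm{B\varphi((H_t+W)/E)}_{\gS^2},\qquad z_0=\norm{B\varphi(H_t/E)}_{\gS^2},$$
where $\gS^m$ denotes the Schatten class. The channel contributes $z^2-z_0^2$. By~\eqref{eq:count} and~\eqref{eq:channel}, $z^2+z_0^2\leq CE/|k|$.

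The operator $\Xi=\varphi((H_t+W)/E)-\varphi(H_t/E)$ has rank at most $CE^{-1/2}$. By Fourier inversion and Duhamel's formula, functions in $C_c^\infty(\R)$ are Lipschitz for the operator norm. Applying this to $\varphi(\lambda)$ and $\lambda\varphi(\lambda)$, we find $\norm\Xi\leq C\omega/E$ and $\norm{H_t\Xi}\leq C\omega$. Lemma~\ref{lem:elliptic} gives $\norm{B\Xi}\leq C\omega/(Ek^2)$, so that
$$|z-z_0|\leq\norm{B\Xi}_{\gS^2}\leq C\omega E^{-\frac54}k^{-2}.$$
Therefore $|z^2-z_0^2|\leq C|k|^{-1}\min(E,\omega E^{-3/4}|k|^{-3/2})$. Each label occurs $2|k|$ times, so the sum over all channels is at most
\[C\int_0^\infty\min\big(E,\omega E^{-\frac34}k^{-\frac32}\big)\,dk=3C\omega^{\frac23}E^{-\frac16}.\qedhere\]
\end{proof}

\subsection{The semi-classical levels}

We first need a bound on the kinetic energy $T:=\min(|p|^2,|p|)$.

\begin{lemma}[Kinetic energy]\label{lem:kinetic}
Let $0\leq t\leq\kappa$, $n\geq1$, and let $0\leq\gamma\leq1$ satisfy $\tr\gamma\leq n$ and $\tr|H_t|\gamma<\infty$. Then
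\begin{equation}
\tr T\gamma+\norm{\rho_\gamma*|x|^{-1}}_\infty\leq C_t\Big(\tr H_t\gamma+2\,\tr|H_t|P^-_0\gamma+Cn^{\frac13}\Big).
\label{eq:kinetic}
\end{equation}
If $\gamma\leq\1(-1\leq H_t+W\leq0)$ for some operator $0\leq W\leq n^{-1/3}$, then the left side is at most $C_tn^{1/3}$.
\end{lemma}

\begin{proof}
Summing the eigenvalues of the non-relativistic hydrogen atom gives, for $\epsilon>0$ and $z\in\R^3$,
\begin{equation}
\tr|x-z|^{-1}\gamma\leq\epsilon\,\tr p^2\gamma+C\epsilon^{-1}n^{\frac13}.
\label{eq:hydrogen}
\end{equation}
This settles the case $t=0$. For $t>0$ we claim that
\begin{equation}
T\leq C_t\big(|H_t|+(1+|x|)^{-1}\big).
\label{eq:T}
\end{equation}
Undoing the dilation, it suffices to prove $\pscal{\psi,|D_0-1|\psi}\leq Cm^2$ for $\psi\in H^{1/2}$, where
$$m=\norm{|D_t-1|^{\frac12}\psi}+\norm{(1+|x|)^{-\frac12}\psi}.$$
By~\eqref{eq:MM}, $\norm{(D_t-1)\psi}_{H^{-1/2}}\leq Cm$. Let $\theta\in C_c^\infty$ be equal to $1$ on the unit ball. From
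$$D_t\theta\psi=\theta(D_t-1)\psi+(\theta-i\alp\cdot\nabla\theta)\psi$$
we get $\norm{\theta\psi}_{H^{1/2}}\leq Cm$, hence $\norm{|x|^{-1/2}\psi}\leq Cm$. By Kato's inequality it follows that $\norm{(D_0-1)\psi}_{H^{-1/2}}\leq Cm$. So $\psi^-=\1(D_0<0)\psi$ satisfies $\norm{\psi^-}_{H^{1/2}}\leq Cm$. Now~\eqref{eq:T} follows from
$$\pscal{\psi,|D_0-1|\psi}=\pscal{\psi,(D_t-1+t|x|^{-1})\psi}+2\pscal{\psi^-,(|D_0|+1)\psi^-}.$$

Let $\Pi=\1(|p|\leq L)$ with $L\geq1$. For $v\geq0$ we have $v\leq2\Pi v\Pi+2\Pi^\perp v\Pi^\perp$. Since $p^2\Pi\leq LT$ and $\Pi^\perp\leq T/L$, the bound~\eqref{eq:hydrogen} for $\Pi\gamma\Pi$ with $\epsilon=L^{-2}$ gives
$$\tr(1+|x|)^{-1}\gamma\leq4L^{-1}\tr T\gamma+CL^2n^{\frac13}.$$
For $L$ large, \eqref{eq:T} thus implies $\tr T\gamma\leq C_t(\tr|H_t|\gamma+n^{1/3})$. The same splitting with $L=1$, and Kato's inequality for the high momenta, gives $\norm{\rho_\gamma*|x|^{-1}}_\infty\leq C(\tr T\gamma+n^{1/3})$. Finally, $\tr|H_t|\gamma$ is at most the parenthesis in~\eqref{eq:kinetic}, by~\eqref{eq:mono}.

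For the last statement we use a classical formula. Let $A$ be self-adjoint and invertible, let $W$ be bounded and self-adjoint, and put $P=\1(A<0)$, $P'=\1(A+W\geq0)$. Differentiating $Pe^{-s|A|}e^{-s|A+W|}P'$ in $s$, we obtain
\begin{equation}
PP'=\int_0^\infty Pe^{-s|A|}\,W\,e^{-s|A+W|}P'\,ds.
\label{eq:Sylvester}
\end{equation}
For $A=H_t+t^{-2}$ this gives $\norm{|A|^{1/2}PP'}\leq C\norm W$. Hence $\tr|H_t|P_0^-\gamma\leq Cn\norm W^2\leq Cn^{1/3}$, while $\tr H_t\gamma\leq0$.
\end{proof}

For $y,\xi\in\R^3$ and the canonical basis $e_1,e_2$ of $\C^2$, we introduce the coherent states
$$\Phi_{y,\xi,\ell}(x)=\pi^{-\frac34}h^{\frac94}e^{-h^3|x-y/h^2|^2/2}e^{ih\xi\cdot x}e_\ell,$$
which we identify with four-spinors having no lower component. The operator $(2\pi h)^{-3}\sum_\ell\iint|\Phi_{y,\xi,\ell}\rangle\langle\Phi_{y,\xi,\ell}|\,dy\,d\xi$ is the projection onto the upper components. In the variables $y=h^2x$ and $\xi=p/h$, these states have width $h^{1/2}$.

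\begin{lemma}[Weyl limits]\label{lem:Weyl}
Fix $t\in[0,\kappa]$. Let $W_h\in\cW(\Lambda h^2)$ be such that $h^{-2}W_h(\cdot/h^2)\to w$ locally uniformly on $\R^3\setminus\{0\}$, and set $v=|y|^{-1}-w$. For $\lambda<0$, let $\Pi_\lambda$ be the projection onto the $\psi_j$ with $\lambda_j\leq h^2\lambda$. Then
\begin{equation}
m_h(y,\xi):=\sum_\ell\pscal{\Phi_{y,\xi,\ell},\Pi_\lambda\Phi_{y,\xi,\ell}}\to2\cdot\1\big(\xi^2/2<v(y)+\lambda\big)\quad\text{in }L^1(\R^6)
\label{eq:Husimi}
\end{equation}
and
\begin{equation}
h^3\tr\Pi_\lambda\to\cN(\lambda):=\frac{2^{3/2}}{3\pi^2}\int(v+\lambda)_+^{\frac32}.
\label{eq:Weyl}
\end{equation}
If $t>0$, then for every $\zeta\in C_c((-\infty,0))$,
\begin{equation}
\frac1h\sum_j\zeta(\lambda_j/h^2)\,Q_j\to\frac1{\sqrt2\,\pi^2}\iint\zeta(\lambda)\big(v(y)+\lambda\big)_+^{\frac52}\,dy\,d\lambda.
\label{eq:WeylQ}
\end{equation}
\end{lemma}

\begin{proof}
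Let $\Phi=\Phi_{y,\xi,\ell}$ with $y\neq0$, and let $\tilde\Phi=(\Phi,\frac t2\sig\cdot p\,\Phi)$. Then $\norm{\tilde\Phi-\Phi}\to0$ and
$$(H_t+W_h)\tilde\Phi=\Big((H_0+W_h)\Phi\,,\ \frac t2(W_h-|x|^{-1})\,\sig\cdot p\,\Phi\Big).$$
It follows that $\norm{(h^{-2}(H_t+W_h)-\xi^2/2+v(y))\tilde\Phi}\to0$. By the spectral theorem, the convergence in~\eqref{eq:Husimi} holds almost everywhere. As $0\leq m_h\leq2$, we only have to prove tightness.

The marginals of $(2\pi)^{-3}m_h$ are the position and momentum densities of $h^3\sum_{\lambda_j\leq h^2\lambda}|u_j\rangle\langle u_j|$ in the variables $y$ and $\xi$, smeared at the scale $h^{1/2}$. By~\eqref{eq:mono}, \eqref{eq:virial} and Lemma~\ref{lem:kinetic},
\begin{equation}
\tr\Pi_\lambda=O(h^{-3}),\qquad\sum_{\lambda_j\leq h^2\lambda}\norm{\chi_j}^2=O(h^{-1}),\qquad\tr T\Pi_\lambda=O(h^{-1}).
\label{eq:apriori}
\end{equation}
The last bound gives tightness in $\xi$. Next, let $\theta$ be a real smooth function vanishing near $0$, with $\theta$ and $\nabla\theta$ bounded, and let $\theta_h(x)=\theta(h^2x)$. Testing the second equation in~\eqref{eq:system} against $\theta_h\chi_j$, we find
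\begin{equation}
\Big|\int\theta_h\Big((2+t^2U_j)|\chi_j|^2-U_j|u_j|^2\Big)\Big|\leq h^2\norm{\nabla\theta}_\infty\norm{\chi_j}.
\label{eq:local}
\end{equation}
Note that $2+t^2U_j\geq1/2$. Choose $\theta\geq0$ supported in $|y|\geq2/|\lambda|$ and equal to $1$ for $|y|\geq3/|\lambda|$. Then $U_j\leq-h^2|\lambda|/2$ on the support of $\theta_h$, and
\begin{equation}
\int\theta_h\big(|\chi_j|^2+h^2|u_j|^2\big)\leq C_\lambda h^2\norm{\chi_j}.
\label{eq:Agmon}
\end{equation}
With~\eqref{eq:apriori} we get $h^3\sum_{\lambda_j\leq h^2\lambda}\int\theta_h|u_j|^2=O(h)$, which gives tightness in $y$. This proves~\eqref{eq:Husimi}. Since the lower components have total mass $O(h^{-1})$, \eqref{eq:Weyl} follows.

We turn to~\eqref{eq:WeylQ}. In the variables $(y,\lambda)$, consider the measures
$$\nu_h=h^3\sum_j|u_j|^2dx\otimes\delta_{\lambda_j/h^2},\qquad\tilde\nu_h=h\sum_j|\chi_j|^2dx\otimes\delta_{\lambda_j/h^2}$$
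on $(\R^3\setminus\{0\})\times(-\infty,0)$. Since~\eqref{eq:Husimi} holds for all $\lambda<0$, $\nu_h$ converges vaguely to $\sqrt2\,\pi^{-2}(v+\lambda)_+^{1/2}dy\,d\lambda$. On a compact set only $O(h^{-3})$ indices contribute. For these, $\norm{\chi_j}=O(h)$ and $U_j/h^2=v+\lambda_j/h^2+o(1)$. So~\eqref{eq:local} shows that $\tilde\nu_h$ converges vaguely to $(v+\lambda)/2$ times the limit of $\nu_h$. After one more multiplication by $U_j/h^2$, we obtain~\eqref{eq:WeylQ} with any cutoff $\theta\in C_c^\infty(\R^3\setminus\{0\})$ inserted in $Q_j$ and in the integral.

It remains to remove this cutoff; the constants may now depend on $\zeta$. By~\eqref{eq:Agmon}, large values of $|y|$ contribute $O(h)$ to the left side of~\eqref{eq:WeylQ}. For $|y|\leq\epsilon\leq1$ we use $|U_j|\leq C/|x|$. By~\eqref{eq:count} and~\eqref{eq:channel}, the channels with $|k|\leq\eta/h$, where $\eta\leq1$, contribute at most $C\eta$. In the other channels Lemma~\ref{lem:elliptic} gives $\norm{\chi_j/|x|}\leq C_\eta h^3$, so that
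$$\int_{|x|\leq\epsilon/h^2}\frac{|\chi_j|^2}{|x|}\leq C_\eta\,\epsilon\,h^4.$$
They contribute at most $C_\eta\epsilon$. We let $h\to0$, then $\epsilon\to0$, and finally $\eta\to0$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:linear}}

\subsubsection*{$\bullet$ Varying the speed of light}
Fix $h$ and $W=W_h$. For $t\in(0,\kappa]$ and non-real $z$, the map $H_t+W-z:H^{1/2}\to H^{-1/2}$ is invertible and analytic in $t$. In each channel the eigenvalues in $[-1,0)$ are simple. They are therefore analytic in $t$, and so are their eigenfunctions in $H^{1/2}$. By~\eqref{eq:system}, their derivative is
$$\pscal{\psi,(\partial_tH_t)\psi}=-\frac2t\,{\rm Re}\,\pscal{\chi,\sig\cdot p\,u}+\frac4t\norm\chi^2=-2t\pscal{\chi,U\chi}.$$
As $t\to0$, the resolvent converges in norm to $(H_0+W-z)^{-1}\oplus0$; this is the usual non-relativistic limit for potentials which are relatively bounded with respect to $\alp\cdot p$~\cite[Sec.~6.1]{Tha92}. Thus $\lambda_j(\cdot,W)$ is continuous on $[0,\kappa]$. Where it is negative and $t>0$, it is piecewise analytic, with a derivative which is bounded by~\eqref{eq:sumQ}. So it is Lipschitz, and $\partial_t\lambda_j=-2tQ_j$ almost everywhere. The same holds for $W=0$, where~\eqref{eq:sumQ0} allows us to sum over all $j$. We arrive at
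\begin{equation}
S_\kappa(W_h)-S_0(W_h)-s(\kappa)=\int_0^\kappa2t\,R_h(t)\,dt,\qquad R_h:=\sum_{j\geq1}Q^0_j-\sum_{j\leq N}Q_j.
\label{eq:FH}
\end{equation}

\subsubsection*{$\bullet$ Proof of~\eqref{eq:linear1}}
For $M\geq\Lambda$ and $\lambda\leq0$, let
$$\zeta_M(\lambda)=1-\sum_{i\geq0}\varphi\big((4/5)^i\lambda/M\big)^2.$$
This function takes values in $[0,1]$, equals $1$ on $[-4M/5,0]$ and vanishes below $-M$. We take $M$ so large that $\zeta_M(\lambda_j/h^2)=1$ for all $j>N$, which is possible by~\eqref{eq:mono}. Summing Lemma~\ref{lem:deep} over $E=(5/4)^iMh^2$, $i\geq0$, we obtain
\begin{equation}
\Big|R_h-\sum_{j\geq1}\zeta_M(\lambda^0_j/h^2)Q_j^0+\sum_{j\leq N}\zeta_M(\lambda_j/h^2)Q_j\Big|\leq CM^{-\frac16}h.
\label{eq:split}
\end{equation}
By~\eqref{eq:sumQ} and~\eqref{eq:sumQ0}, both sums are $O(h)$ for fixed $M$. Hence $|R_h|\leq Ch$ uniformly in $t$, and~\eqref{eq:linear1} follows.

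\subsubsection*{$\bullet$ Proof of~\eqref{eq:linear2}}
Fix $t>0$ and $M$. In the first sum of~\eqref{eq:split}, the levels above $-\epsilon h^2$ contribute $O(\epsilon^{1/2}h)$ by~\eqref{eq:sumQ0}. So~\eqref{eq:WeylQ} with $w=0$ remains valid for $\zeta=\zeta_M$.

For the second sum we take $v=|y|^{-1}-w_q$. The function $\cN$ is continuous and strictly increasing, and it tends to $q$ as $\lambda\uparrow-\mu_q$. Let $\lambda<\lambda'<-\mu_q$. We multiply $\zeta_M$ by a continuous cutoff which equals $1$ below $\lambda$ and $0$ above $\lambda'$. By~\eqref{eq:Weyl}, the restriction $j\leq N$ is then automatic for small $h$, and~\eqref{eq:WeylQ} applies. The cutoff changes at most $(q-\cN(\lambda)+o(1))h^{-3}$ terms. By~\eqref{eq:sumQ} the resulting error is at most
$$C_Mh\Big(\eta+\eta^{-4}\big(q-\cN(\lambda)+o(1)\big)\Big).$$
We let $h\to0$, then $\lambda\uparrow-\mu_q$, then $\eta\to0$, and finally $M\to\infty$. This gives
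\begin{align*}
\lim_{h\to0}\frac{R_h(t)}h&=\frac1{\sqrt2\,\pi^2}\int_{\R^3}\int_{-\infty}^0\Big[\big(|y|^{-1}+\lambda\big)_+^{\frac52}-\1(\lambda<-\mu_q)(v+\lambda)_+^{\frac52}\Big]d\lambda\,dy\\
&=c_{\rm rel}(q),
\end{align*}
where the limit in $M$ is justified because the bracket is non-negative and integrable. Dominated convergence in~\eqref{eq:FH} proves~\eqref{eq:linear2}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A bound on the negative energy component}\label{sec:negative}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $t=\kappa$. We consider a state which is electronic for one operator, and we estimate its energy in the Dirac sea of another one.

\begin{proposition}[Negative energy component]\label{prop:negative}
Let $W$ and $K$ be bounded self-adjoint operators with $\norm W\leq\omega_0$, and let $v\in L^6\cap L^\infty$ be a real function. If $0\leq\gamma\leq P^+_{W+v+K}$ and $\tr\gamma\leq N$, then
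$$\tr|H_\kappa+W|P_W^-\gamma\leq C\Big(N^{\frac23}\norm v_{L^6}^2+\norm{|p|^{-\frac12}K}_{\gS^2}^2\Big),$$
where $C$ depends only on $\kappa$.
\end{proposition}

We use two known results. The first is Cwikel's inequality~\cite{Cwi77}, according to which the singular values of $|p|^{-1/2}v$ satisfy $s_j\leq Cj^{-1/6}\norm v_{L^6}$. The second concerns double operator integrals with respect to two self-adjoint operators. If the symbol is the divided difference of a $1$-Lipschitz function, then such an integral is bounded on $\gS^m$ for $1<m<\infty$, with a bound depending only on $m$~\cite{PS11}. The case needed here goes back to Davies~\cite{Dav88}.

\begin{proof}
Let $A=H_\kappa+\kappa^{-2}+W$ and $A'=A+v+K$, and let $P=\1(A<0)$ and $P'=\1(A'\geq0)$. Since $|H_\kappa+\kappa^{-2}|\geq4\omega_0$, we have $\norm{A\psi}\geq\frac34\norm{(H_\kappa+\kappa^{-2})\psi}$. By~\eqref{eq:MM} and the operator monotonicity of the square root, $|A|\geq c(1+|p|)$. In particular $|H_\kappa+W|\leq C|A|$.

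Formula~\eqref{eq:Sylvester} gives $|A|^{1/2}PP'=\mathcal T\big(|A|^{-1/2}(v+K)\big)$, where
$$\mathcal T(Y):=|A|\int_0^\infty Pe^{-s|A|}\,Y\,e^{-s|A'|}P'\,ds.$$
This is the double operator integral with symbol $\1(a<0\leq a')\,a/(a-a')$. Up to the projections $P$ and $P'$, the symbol is the divided difference of $a\mapsto\min(a,0)$. So $\mathcal T$ is bounded on $\gS^m$ for $1<m<\infty$ and, by real interpolation, on the weak class $\gS^{6,\infty}$. Hence $Y_1=\mathcal T(|A|^{-1/2}v)$ and $Y_2=\mathcal T(|A|^{-1/2}K)$ satisfy
$$s_j(Y_1)\leq Cj^{-\frac16}\norm v_{L^6},\qquad\norm{Y_2}_{\gS^2}\leq C\norm{|p|^{-\frac12}K}_{\gS^2}.$$
Since $\gamma=P'\gamma P'$, $0\leq\gamma\leq1$ and $\tr\gamma\leq N$, we conclude that
\[\tr|A|P\gamma=\norm{(Y_1+Y_2)\gamma^{\frac12}}_{\gS^2}^2\leq2\sum_{j\leq N}s_j(Y_1)^2+2\norm{Y_2}^2_{\gS^2}.\qedhere\]
\end{proof}

The proposition will be combined with
\begin{equation}
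\norm{\rho*|x|^{-1}}_{L^6}^2\leq C\cD(\rho),\qquad\norm{|p|^{-\frac12}K_\gamma}_{\gS^2}^2\leq\frac\pi2X(\gamma).
\label{eq:norms}
\end{equation}
The first bound is Sobolev's inequality and holds for signed $\rho$. The second is the dual form of Kato's inequality, applied in $x$ for fixed $y$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We set $h=Z^{-1/3}$, which we assume to be small. For $t\in\{0,\kappa\}$ let
$$\cF_t(\gamma):=\tr H_t\gamma+\frac{h^3}2\big(\cD(\rho_\gamma)-bX(\gamma)\big),\qquad W_\gamma:=h^3\big(\rho_\gamma*|x|^{-1}-bK_\gamma\big).$$
After the dilation, admissibility means $\gamma\leq P^+_{W_\gamma}$, which is no restriction for $t=0$. The infimum $e_{t,b}$ of $\cF_t$ over admissible states satisfies
$$\alpha^{-2}E_b^{\rm DF}(\kappa,\alpha,N)=Z^2e_{\kappa,b},\qquad E_b^{\rm HF}(Z,N)=Z^2e_{0,b}.$$
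We will use the excess energy
$$\delta_W(\gamma):=\tr(H_t+W)P_W^+\gamma-S_t(W)\geq0.$$
By Kato's inequality, any self-adjoint Hilbert-Schmidt operator $G$ satisfies
\begin{equation}
X(G)\leq\frac\pi2\tr|p|G^2\leq\frac\pi2\Big(Lh\,\tr G^2+\frac{\tr TG^2}{Lh}\Big),\qquad 0<L\leq h^{-1}.
\label{eq:X}
\end{equation}
In particular $X(\gamma)=O(h^{-2})$ for states with $\tr T\gamma=O(h^{-1})$.

Our reference is the non-relativistic reduced problem $e_{0,0}$, which is convex. It has a minimizer $\gamma_*$, whose density $\rho_*$ is unique and therefore radial~\cite{Sol91}. Let $W_*=h^3\rho_**|x|^{-1}$. By convexity $\delta_{W_*}(\gamma_*)=0$ for $t=0$, and
\begin{equation}
e_{0,0}=S_0(W_*)-\frac{h^3}2\cD(\rho_*)\geq S_0\big(h^3\rho*|x|^{-1}\big)-\frac{h^3}2\cD(\rho)
\label{eq:dual}
\end{equation}
for the density $\rho$ of any state. Since $\tr H_0\gamma_*\leq0$, Lemma~\ref{lem:kinetic} gives $\tr T\gamma_*\leq Ch^{-1}$ and $W_*\in\cW(Ch^2)$. For $q\leq1$, we also recall the classical Thomas-Fermi limit
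\begin{equation}
h^4\cD\big(\rho_*-h^3\rho_q(h^2\cdot)\big)\to0,
\label{eq:TFdensity}
\end{equation}
which follows from the leading order upper and lower bounds on the energy, on keeping the square $\cD$ in the latter; see~\cite{LS77} and~\cite[Sec.~V]{Lie81}. By~\eqref{eq:norms}, $h^{-2}W_*(\cdot/h^2)\to w_q$ in $L^6$. These functions are uniformly Lipschitz away from the origin, so $W_*$ satisfies~\eqref{eq:TFlimit}.

\subsection{The exchange energy}

For $q\leq1$, let $\Omega=\{(y,\xi):\xi^2/2<V_q(y)\}$ and
$$\Gamma:=(2\pi h)^{-3}\sum_\ell\iint_\Omega|\Phi_{y,\xi,\ell}\rangle\langle\Phi_{y,\xi,\ell}|\,dy\,d\xi.$$
We have $0\leq\Gamma\leq1$, $\tr\Gamma=qh^{-3}$ and $\tr p^2\Gamma=O(h^{-1})$.

\begin{lemma}[Dirac's formula]\label{lem:exchange}
Let $q\leq1$ and $t\in\{0,\kappa\}$, and let $W_h\in\cW(\Lambda h^2)$ satisfy~\eqref{eq:TFlimit}. Let $\gamma=\gamma_h$ be states such that $\tr T\gamma=O(h^{-1})$ and $\delta_{W_h}(\gamma)=o(h^{-1})$. Then
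$$h^2X(\gamma-\Gamma)\to0,\qquad h^2X(\gamma)\to2c_{\rm X}(q).$$
\end{lemma}

\begin{proof}
Let $\lambda<\lambda'<-\mu_q$. By~\eqref{eq:Weyl}, $h^2\lambda'<\lambda_N\leq0$ for small $h$. Subtracting $\lambda_N$ from $H_t+W_h$ and using $\tr\gamma\leq N$, we find
$$\delta_{W_h}(\gamma)\geq\sum_{\lambda_j<\lambda_N}(\lambda_N-\lambda_j)\big(1-\pscal{\psi_j,\gamma\psi_j}\big)\geq h^2(\lambda'-\lambda)\,\tr\Pi_\lambda(1-\gamma).$$
Hence $h^3\tr\Pi_\lambda\gamma\to\cN(\lambda)$. By~\eqref{eq:Husimi}, also $h^3\tr\Pi_\lambda\Gamma\to\cN(\lambda)$. For $G=\gamma$ and $G=\Gamma$ we therefore have
$$h^3\norm{G-\Pi_\lambda}_{\gS^2}^2\leq h^3\tr(G+\Pi_\lambda-2\Pi_\lambda G)\leq q-\cN(\lambda)+o(1).$$
Letting $\lambda\uparrow-\mu_q$, we obtain $h^3\norm{\gamma-\Gamma}_{\gS^2}^2\to0$. Since $(\gamma-\Gamma)^2\leq2\gamma+2\Gamma$, \eqref{eq:X} gives $\limsup h^2X(\gamma-\Gamma)\leq C/L$ for every $L$. This is the first claim.

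It remains to compute $X(\Gamma)$. In the variables $(y,\xi)$, the Weyl symbol $a_h$ of $\Gamma$ is the convolution of $\1_\Omega$ with a normalized Gaussian of width $h^{1/2}$. Writing $\check a(y,z)=(2\pi)^{-3}\int a(y,\xi)e^{i\xi\cdot z}d\xi$, we have
$$h^2X(\Gamma)=2\iint\frac{|\check a_h(y,z)|^2}{|z|}\,dy\,dz.$$
By Kato's inequality, this expression is continuous on $L^2((1+|\xi|)dy\,d\xi)$, and $a_h\to\1_\Omega$ in that space. The integral of $|\xi-\xi'|^{-2}$ over two copies of a ball of radius $P$ equals $4\pi^2P^4$. So the limit is
\[2(2\pi)^{-6}\cdot4\pi\cdot4\pi^2\int(2V_q)^2=2c_{\rm X}(q).\qedhere\]
\end{proof}

\subsection{Lower bound}

\begin{proposition}[Lower bound in terms of the linear problem]\label{prop:lower}
Let $t\in\{0,\kappa\}$. Every admissible state satisfies
\begin{equation}
\cF_t(\gamma)\geq c\,\tr T\gamma-Ch^{-1}.
\label{eq:coercive}
\end{equation}
If moreover $\tr T\gamma=O(h^{-1})$, then
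\begin{multline}
\cF_t(\gamma)\geq e_{0,0}+S_t(W_*)-S_0(W_*)-\frac{bh^3}2X(\gamma)\\
+\delta_{W_*}(\gamma)+\frac{h^3}4\cD(\rho_\gamma-\rho_*)-O(h^4).
\label{eq:lower}
\end{multline}
\end{proposition}

\begin{proof}
We treat $t=\kappa$; for $t=0$ the terms containing $P^-$ are absent. Proposition~\ref{prop:negative} with $W=0$, together with~\eqref{eq:norms} and~\eqref{eq:K}, gives $\tr|H_\kappa|P_0^-\gamma\leq Ch^4\cD(\rho_\gamma)$. By Lemma~\ref{lem:kinetic} and~\eqref{eq:X},
$$\cF_\kappa(\gamma)\geq(c-Ch^2)\,\tr T\gamma+\Big(\frac{h^3}2-Ch^4\Big)\cD(\rho_\gamma)-Ch^{-1}.$$
This implies~\eqref{eq:coercive}. Next we complete the square in the direct term and use the equality in~\eqref{eq:dual}. This yields the identity
\begin{multline*}
\cF_\kappa(\gamma)=e_{0,0}+S_\kappa(W_*)-S_0(W_*)-\frac{bh^3}2X(\gamma)\\
+\delta_{W_*}(\gamma)+\frac{h^3}2\cD(\rho_\gamma-\rho_*)-\tr|H_\kappa+W_*|P^-_{W_*}\gamma.
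\end{multline*}
We apply Proposition~\ref{prop:negative} with $W=W_*$, $v=h^3(\rho_\gamma-\rho_*)*|x|^{-1}$ and $K=-bh^3K_\gamma$. It bounds the last trace by $Ch^4\cD(\rho_\gamma-\rho_*)+Ch^6X(\gamma)$, and~\eqref{eq:lower} follows.
\end{proof}

\subsection{Upper bound}

We construct an admissible state by a compactness argument, which replaces S\'er\'e's retraction~\cite{Ser22} used in~\cite{FLT}. As in~\cite{MS24}, we look for a rotation-invariant state.

\begin{proposition}[A self-consistent trial state]\label{prop:upper}
Let $t=\kappa$. There is an admissible state $\gamma_1$ with a radial density $\rho_1$, such that $W_1:=h^3\rho_1*|x|^{-1}\in\cW(Ch^2)$ and
\begin{equation}
\cF_\kappa(\gamma_1)\leq e_{0,0}+S_\kappa(W_1)-S_0(W_1)+\frac{bh^3}2\big(X(\gamma_1-\gamma_2)-X(\gamma_2)\big)+Ch^4.
\label{eq:upper}
\end{equation}
Here $\gamma_2$ is the projection onto the eigenfunctions of $H_\kappa+W_1$ with $j\leq N$ and $\lambda_j<0$. In addition, $\tr T(\gamma_1+\gamma_2)\leq Ch^{-1}$.
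\end{proposition}

\begin{proof}
Let $w(x)=\min(\Lambda h^2,h^3N/|x|)$, where $\Lambda$ is chosen below. Let $\cK$ be the set of operators $0\leq W\leq w$ which commute with the action of $SU(2)$ by rotations on spinors. It is convex, and it is compact and metrizable for the weak operator topology.

Each $W\in\cK$ can be written as $w^{1/2}Bw^{1/2}$ with $0\leq B\leq1$, and weak convergence of $W$ implies that of $B$. The operator $w^{1/2}(H_\kappa+i)^{-1}$ is compact. Hence $W$ is relatively compact and, by the resolvent formula, $W\mapsto(H_\kappa+W+i)^{-1}$ is continuous from $\cK$ to the norm topology.

\subsubsection*{$\bullet$ A continuous filling of the levels}
Let $\tau=h^7$ and
$$G(W)=\tau^{-1}P^+_W\big(-H_\kappa-W-\tau\big)_+.$$
The spectrum of $H_\kappa+W$ avoids $(-2\kappa^{-2}+\omega_0,-1)$. So $G(W)$ is a fixed continuous and compactly supported function of $H_\kappa+W$. By~\eqref{eq:mono} its rank is bounded on $\cK$, and it is therefore continuous in $\gS^2$.

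Let $\gamma(W)$ be the point closest to $G(W)$ in the closed convex subset $\{0\leq\gamma\leq1,\ \tr\gamma\leq N\}$ of $\gS^2$. It depends continuously on $W$. Explicitly, it has the eigenfunctions $\psi_j$ of $H_\kappa+W$, with the occupation numbers
$$n_j=\min\big(1,(-\lambda_j/\tau-1-\mu)_+\big),$$
where $\mu\geq0$ and $\mu(N-\sum n_j)=0$. In particular $\gamma(W)$ is rotation-invariant. Its rank is bounded, so it is also continuous in trace norm. For every $j$ we have $(\lambda_j+\tau\mu)n_j\leq\min(0,\lambda_j+\tau\mu+2\tau)$. Summing over $j$, we get
\begin{equation}
\tr(H_\kappa+W)\gamma(W)\leq S_\kappa(W)+2\tau N.
\label{eq:filling}
\end{equation}

\subsubsection*{$\bullet$ The fixed point}
As soon as $\Lambda h^2\leq N^{-1/3}$, Lemma~\ref{lem:kinetic} gives
$$\tr T\gamma(W)+\norm{\rho_{\gamma(W)}*|x|^{-1}}_\infty\leq C_2h^{-1},$$
with $C_2$ independent of $\Lambda$. We choose $\Lambda=C_2$. By Newton's theorem and~\eqref{eq:K}, the map $W\mapsto W_{\gamma(W)}$ sends $\cK$ into itself. It is weakly continuous, because $\gamma\mapsto\pscal{\psi,W_\gamma\psi}$ is continuous in trace norm for every $\psi\in C_c^\infty$. The Schauder-Tychonoff theorem provides a fixed point $W$. The state $\gamma_1=\gamma(W)$ is admissible, and $W=W_1-bh^3K_{\gamma_1}$ with $W_1\in\cW(\Lambda h^2)$. Lemma~\ref{lem:kinetic} also gives $\tr T\gamma_2\leq Ch^{-1}$.

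\subsubsection*{$\bullet$ The energy of $\gamma_1$}
We have $\gamma_2\leq P^+_{W_1}$. Proposition~\ref{prop:negative} with $v=0$ and $K=bh^3K_{\gamma_1}$ gives $\tr|H_\kappa+W|P_W^-\gamma_2\leq Ch^6X(\gamma_1)\leq Ch^4$. Therefore
$$S_\kappa(W)\leq\tr(H_\kappa+W)P_W^+\gamma_2\leq S_\kappa(W_1)-bh^3X(\gamma_1,\gamma_2)+Ch^4.$$
We insert this bound and~\eqref{eq:filling} in
$$\cF_\kappa(\gamma_1)=\tr(H_\kappa+W)\gamma_1-\frac{h^3}2\cD(\rho_1)+\frac{bh^3}2X(\gamma_1).$$
Since $-\frac{h^3}2\cD(\rho_1)\leq e_{0,0}-S_0(W_1)$ by~\eqref{eq:dual}, we obtain~\eqref{eq:upper}.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

For $t\in\{0,\kappa\}$, let $\gamma^t$ be admissible with $\cF_t(\gamma^t)\leq e_{t,b}+h^2$. The zero state is admissible, so $e_{t,b}\leq0$, and~\eqref{eq:coercive} gives $\tr T\gamma^t=O(h^{-1})$. All the exchange terms in~\eqref{eq:lower} and~\eqref{eq:upper} are then $O(h)$. We apply~\eqref{eq:linear1} to $W_*$ and $W_1$, and we use $\gamma_*$ as a trial state for $t=0$. This gives
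$$e_{\kappa,b}=e_{0,0}+s(\kappa)+O(h),\qquad e_{0,b}=e_{0,0}+O(h),$$
which proves~\eqref{eq:main1}. It also gives $\cF_\kappa(\gamma_1)=e_{\kappa,b}+O(h)$. Returning to~\eqref{eq:lower}, we deduce that
\begin{equation}
\delta_{W_*}(\gamma)+h^3\cD(\rho_\gamma-\rho_*)=O(h)\qquad\text{for }\gamma\in\{\gamma^0,\gamma^\kappa,\gamma_1\},
\label{eq:bootstrap}
\end{equation}
each with its own value of $t$.

Assume now that $q\leq1$. By~\eqref{eq:bootstrap}, the limit~\eqref{eq:TFdensity} holds for $\rho_1$ as well, so $W_1$ satisfies~\eqref{eq:TFlimit}. Thus~\eqref{eq:linear2} applies to both $W_*$ and $W_1$. Lemma~\ref{lem:exchange} applies to $\gamma_*$, $\gamma^0$, $\gamma^\kappa$ and $\gamma_1$ with the potential $W_*$, and to $\gamma_2$ with the potential $W_1$. For these five states we have $\frac{h^3}2X(\gamma)=c_{\rm X}(q)h+o(h)$. Moreover $h^3X(\gamma_1-\gamma_2)=o(h)$, since both states are close to $\Gamma$. The upper and lower bounds now agree to order $h$, and
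\begin{align*}
e_{\kappa,b}&=e_{0,0}+s(\kappa)+\big(\kappa^2c_{\rm rel}(q)-b\,c_{\rm X}(q)\big)h+o(h),\\
e_{0,b}&=e_{0,0}-b\,c_{\rm X}(q)\,h+o(h).
\end{align*}
Subtracting and multiplying by $Z^2$, we obtain~\eqref{eq:main2}.

Finally, let $N=Z$. The Hartree-Fock energy $E_1^{\rm HF}(Z,Z)$ has the expansion~\eqref{eq:NR}, by~\cite{FS94,Ivr12} and~\cite{Bac92,GS94}. The second line above shows that $E_0^{\rm HF}=E_1^{\rm HF}+c_{\rm X}(1)Z^{5/3}+o(Z^{5/3})$. Inserting these two facts in~\eqref{eq:main2} gives~\eqref{eq:main3}.\qed

\end{document}
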